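\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exam}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbf H}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\EG}{\underline{E}G}
\newcommand{\uk}{\underline{k}}

\begin{document}
\title{Groups with periodic cohomology and proper actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a group of type $FP_\infty$ has periodic cohomology after some
steps if and only if it acts freely and properly on some $S^n\times\R^m$, and
that such a group has a finite dimensional classifying space for proper actions.
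This settles two conjectures of Mislin and Talelli for groups of type $FP_\infty$.
For arbitrary groups, we characterize mod $p$ periodicity by proper actions on
mod $p$ acyclic complexes.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about groups whose cohomology functors repeat in high degrees.
Let $p$ be a prime and let $R$ be $\Z$ or $\Z/p\Z$.

\begin{defi}
A group $G$ has periodic cohomology over $R$ after $s$ steps, if there is a
$q>0$ such that the functors $H^j(G,-)$ and $H^{j+q}(G,-)$ on $RG$-modules are
naturally equivalent for all $j>s$. If $R$ is not mentioned, then $R=\Z$.
\end{defi}

The equivalences are not assumed to come from a cup product. A finite group has
periodic cohomology exactly when its abelian subgroups are cyclic, and Swan
\cite{Sw} showed that it then acts freely on a finite complex homotopy equivalent
to a sphere. For infinite groups one has the following.

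\begin{theo}[Adem--Smith \cite{AS}]\label{AS}
There is a finite dimensional free $G$-$CW$-complex homotopy equivalent to a
sphere if and only if, for some $e\in H^q(G,\Z)$ with $q>0$, cup product with $e$
is an equivalence $H^j(G,-)\to H^{j+q}(G,-)$ for all large $j$. For countable $G$,
this holds if and only if $G$ acts freely and properly on some $S^n\times\R^m$
with $n,m>0$.
\end{theo}

Two conjectures about a group $G$ with periodic cohomology after some steps come
from the work of Mislin and Talelli (see \cite{MT1}, \cite{T1}, \cite{T2}).
\begin{itemize}
\item[(A)] There is a finite dimensional free $G$-$CW$-complex homotopy equivalent
to a sphere.
\item[(B)] There is a finite dimensional classifying space for proper actions $\EG$.
\end{itemize}
Conjecture (A) is known for groups in Kropholler's class $\mathbf H\mathfrak F$
\cite{T1}, and (B) is known for those among them with a bound on the orders of the
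finite subgroups \cite{MT1}. Emmanouil and Talelli \cite{ET} have recently treated
a larger hierarchically defined class. These results assume that $G$ is built from
simpler groups. Our goal is to construct actions of $G$ from the periodicity itself.
In Section \ref{proofs} we will prove both conjectures for groups of type $FP_\infty$.

\begin{theo}\label{main}
For a group $G$ of type $FP_\infty$ the following are equivalent.
\begin{itemize}
\item[a)] $G$ has periodic cohomology after some steps.
\item[b)] $G$ acts freely and properly on some $S^n\times\R^m$ with $n,m>0$.
\item[c)] $G$ admits a finite dimensional $\EG$, and its finite abelian subgroups
are cyclic.
\end{itemize}
\end{theo}

Modulo $p$ we need neither a finiteness condition nor a bound on the torsion.
As in \cite{MT2}, we say that $G$ has \emph{$\Z/p\Z$-periodic cohomology} if it has
periodic cohomology over $\Z/p\Z$ after some steps, induced by cup product with a
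class in $H^q(G,\Z/p\Z)$.

\begin{theo}\label{modp}
For an arbitrary group $G$ the following are equivalent.
\begin{itemize}
\item[a)] $G$ has periodic cohomology over $\Z/p\Z$ after some steps.
\item[b)] $G$ has $\Z/p\Z$-periodic cohomology.
\item[c)] There is a finite dimensional $\Z/p\Z$-acyclic $G$-$CW$-complex with finite
stabilizers, and $G$ does not contain $\Z/p\Z\times\Z/p\Z$.
\end{itemize}
\end{theo}

The dimensions of these complexes can be controlled well enough to assemble them
over all primes.

\begin{theo}\label{integral}
Let $G$ be a group with periodic cohomology after some steps.
\begin{itemize}
\item[i)] There is a finite dimensional contractible $G$-$CW$-complex with finite
stabilizers if and only if $\cd_\Q G<\infty$.
\item[ii)] If $\cd_\Q G<\infty$, then $G$ satisfies {\rm(A)}.
\item[iii)] If $G$ satisfies {\rm(A)} and, for at least one prime $p$, the orders of
its finite $p$-subgroups are bounded, then $\cd_\Q G<\infty$.
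\end{itemize}
\end{theo}

We do not prove (A) or (B) for all groups; Section \ref{last} says what is missing.

The proofs have two independent ingredients. The first (Section \ref{voronoi}) is
that $\cd_\Q G$ is finite if all the boundary matrices of some resolution are supported
in one finite subset of $G$. The idea that high dimensional chains carried by paths are
negligible is taken from the proof of the Bass conjecture in \cite{O}, and is related to
Guth's principle that small volume implies small width \cite{Gu}. We need it for all
coefficient modules, and obtain it from random Voronoi covers of the kind used in
\cite{MPX}; for averaging over equivariant covers, see \cite{BrS}. The second
ingredient (Section \ref{frobenius}) is the known fact that the Frobenius map kills the
higher homotopy groups of a simplicial commutative $\Z/p\Z$-algebra
\cite[\S 11]{BS}, which we apply to a relative form of Tate cohomology.

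\section{Syzygies and cup products}
For a projective resolution $P_*$ of the $RG$-module $R$ we write $K_j$ for the
syzygies, so that $K_0=R$ and $0\to K_{j+1}\to P_j\to K_j\to0$ is exact. The
following facts are known (cf.~\cite{T1}).

\begin{lemma}\label{basic}
Suppose that $G$ has periodic cohomology over $R$ after $s$ steps, with period $q$.
\begin{itemize}
\item[i)] The same holds for every subgroup of $G$.
\item[ii)] $K_s\oplus Q\cong K_{s+q}\oplus Q'$ for some projective modules $Q,Q'$, which
can be chosen finitely generated if all $P_j$ are.
\item[iii)] If there is an $n$ with $H^j(G,F)=0$ for all $j\ge n$ and all projective
$RG$-modules $F$, then cup product with some $e\in H^*(G,R)$ of positive degree is an
isomorphism on $H^j(G,-)$ for all $j>s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) is Shapiro's Lemma. For ii), the equivalence
$\Ext^1(K_s,-)\cong\Ext^1(K_{s+q},-)$ is induced by a map $f:K_{s+q}\to K_s$ which has an
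inverse $g$ modulo maps factoring through projectives \cite{HR}. Let $1-gf$ factor through
$a:K_{s+q}\to Q$ with $Q$ free, of finite rank if $K_{s+q}$ is finitely generated. Then
$(f,a):K_{s+q}\to K_s\oplus Q$ is split injective. It induces an equivalence on $\Ext^1$,
so its cokernel $Q'$ is projective.

For iii) we replace $q$ by a multiple $\ge n$. The map $f$ represents a class in
$H^{s+q}(G,K_s)$, and the iterated connecting map $H^q(G,R)\to H^{s+q}(G,K_s)$ is
surjective. Let $e$ be a preimage. A chain map representing $e$ induces a map
$K_{s+q}\to K_s$ which differs from $\pm f$ by a map factoring through $P_{s+q-1}$. Thus
cup product with $e$ on $H^j(G,-)=\Ext^{j-s}(K_s,-)$ is $\pm f^*$ for $j>s$.
\end{proof}

\section{Random Voronoi covers and rational dimension}\label{voronoi}

\begin{defi}
A projective resolution $P_*$ of $\Z$ over $\Z G$ has bounded support, if there are a
finite set $S\subset G$ and based free modules $F_j=P_j\oplus P_j'$ such that all
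matrix entries of all the composites $F_j\to P_j\to P_{j-1}\to F_{j-1}$ are supported in $S$.
\end{defi}

\begin{theo}\label{support}
Let $G$ be finitely generated. If $\Z$ has a projective resolution with bounded support,
then $\cd_\Q G<\infty$.
\end{theo}

We will use an invariant form of the Lov\'asz Local Lemma. It is essentially due to
Bernshteyn \cite{Be}; we include the deduction from the finite case.

\begin{lemma}\label{LLL}
Let $G$ be countable and let $(\xi_x)_{x\in G}$ be independent, identically distributed
positive random variables. Let $\mathcal A$ be a countable $G$-invariant family of events,
each $A$ being determined by the variables in a finite nonempty set $V(A)\subset G$, with
$V(gA)=gV(A)$. Call $A$ and $B$ neighbours if $V(A)$ meets $V(B)$. Suppose that, for some
$D\ge2$, every event has at most $D$ neighbours, itself included, and probability at most
$1/(\mathrm eD)$. Then there is a $G$-invariant probability measure on $(0,\infty)^G$ for
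which every $A\in\mathcal A$ has measure zero.
\end{lemma}

\begin{proof}
For a finite family, repeatedly choose by any rule an event which occurs and resample
its variables. By Moser and Tardos \cite[Theorem 1.2]{MoT}, applied with all weights
$1/D$, the expected number of times that a given event is chosen is at most $1/(D-1)$.

For $\mathcal A$ we proceed in rounds. In each round the events get fresh independent
uniform labels in $[0,1]$. We resample the variables of each occurring event whose label
is smaller than the labels of its other occurring neighbours. This rule is
$G$-equivariant. Fix $A$ and $n$, and carry out in round $i\le n$ only the resamplings of
events at distance $\le2(n-i)$ from $A$ in the neighbour graph. Each of these events still
occurs when its turn comes, so this is the beginning of a run of the algorithm for a finite
family. Hence the bound $1/(D-1)$ holds for $A$ in the first $n$ rounds, for every $n$.

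Almost surely, therefore, every variable is eventually constant. An event which occurred
from some round on would be chosen with conditional probability $\ge1/D$ in each later
round, hence infinitely often. So the law of the limit has the required properties.
\end{proof}

Let $S$ be a finite symmetric generating set of $G$ with $1\in S$ and $\Delta=|S|\ge2$.
Let $d$ be the left invariant word metric; a ball of radius $r$ has at most $\Delta^r$
elements. A \emph{path of length $j$} is a sequence $(g_0,\dots,g_j)$ of distinct elements
with $d(g_{i-1},g_i)=1$. We view a point $\mu$ of the simplex spanned by a finite subset of
$G$ as a probability measure on $G$. Given $\lambda\ge1$, we put
$$a_x(\mu)=\exp\Big(-\lambda\sum_g\mu(g)\,d(x,g)\Big),\qquad x\in G.$$
For $\xi\in(0,\infty)^G$ and $x\in B\subset G$, we say that $x$ \emph{wins at $\mu$ in $B$}
if it minimizes $\xi_x/a_x(\mu)$ over $B$.

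\begin{lemma}\label{ties}
Let the $\xi_x$ be independent and exponentially distributed with mean $1$. Let $\sigma$ be
the simplex spanned by a path of length $m$, and let $B\subset G$ be finite. The probability
that at some point of $\sigma$ at least $m+1$ elements win in $B$ is at most
$(\mathrm e\lambda/\sqrt{m+1})^{m+1}$.
\end{lemma}

\begin{proof}
Let $(g_0,\dots,g_m)$ be the path. We use the coordinates $t_j=\mu(\{g_j,\dots,g_m\})$,
$1\le j\le m$, in which $\sigma$ has volume $1/m!$. Then
$$\frac{\partial\log a_x}{\partial t_j}=-\lambda\big(d(x,g_j)-d(x,g_{j-1})\big)
\in\{0,\pm\lambda\}.$$
For $T\subset B$ with $|T|=m+1$, consider
$$\Psi_T:(0,\infty)\times\sigma\to\R^T,\qquad (\tau,t)\mapsto(\tau a_x(t))_{x\in T}.$$
Its Jacobian is $\tau^m\lambda^m\prod_{x\in T}a_x(t)$ times the determinant of a matrix
with entries in $\{0,\pm1\}$. By Hadamard's inequality it has absolute value at most
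$c\,\tau^m\prod_{x\in T}a_x(t)$, where $c=\lambda^m(m+1)^{(m+1)/2}$.

All elements of $T$ win at a common point exactly when $(\xi_x)_{x\in T}=\Psi_T(\tau,t)$
for some $(\tau,t)$ with $\xi_y\ge\tau a_y(t)$ for all $y\in B\setminus T$. We fix the
$\xi_y$, apply the area formula to $\Psi_T$, and then take the expectation over the $\xi_y$.
With $a=\sum_{x\in B}a_x$, this bounds the probability of that event by
$$c\int_\sigma\int_0^\infty\tau^m\mathrm e^{-\tau a(t)}\prod_{x\in T}a_x(t)\,d\tau\,dt
=c\,m!\int_\sigma\prod_{x\in T}\frac{a_x(t)}{a(t)}\,dt.$$
The numbers $a_x/a$ add up to $1$, so the sum over all $T$ of the last integrand is at most
$1/(m+1)!$. The total probability is therefore at most $c/(m+1)!$, and the claim follows
from $(m+1)!\ge((m+1)/\mathrm e)^{m+1}$.
\end{proof}

Let $C_j=\Lambda^{j+1}(\R G)$ be the oriented real chains of the full simplex on the set $G$.
Since simplices have finite stabilizers, $C_*$ is a projective resolution of $\R$ over $\R G$.
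Let $Y_m$ be the simplicial complex whose simplices are the nonempty subsets of paths of
length $\le m$, and let $C_*(Y_m)\subset C_*$ be its chain complex.

\begin{lemma}\label{squeeze}
For large $m$ there is an augmentation preserving $G$-chain map $\theta:C_*(Y_m)\to C_*$
which is zero in degree $m$.
\end{lemma}

\begin{proof}
Put $\lambda=10\log\Delta$ and choose $m\ge3$ with $\sqrt{m+1}\ge\mathrm e\lambda\Delta^{10}$.
For exponentially distributed $\xi_x$, consider the following events, based at $g\in G$.
\begin{itemize}
\item[1)] $\xi_g\notin[\mathrm e^{-\lambda m},\mathrm e^{\lambda m}]$.
\item[2)] For a given path of length $m$ starting at $g$: at some point of its simplex, at
least $m+1$ elements win in the ball of radius $4m$ about $g$.
\end{itemize}
Each has probability at most $2\Delta^{-10m}$, by Lemma \ref{ties} in the second case.
At most $\Delta^m$ events are based at $g$, and they depend only on the variables within
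distance $4m$ of $g$. So each event has at most $D=\Delta^{9m}$ neighbours. As
$2\mathrm e\le\Delta^m$, Lemma \ref{LLL} gives an invariant probability measure $\nu$ on the
set of those $\xi$ for which none of the events occurs.

Fix such a $\xi$. Let $\sigma$ be a simplex of $Y_m$, $g$ a vertex of $\sigma$ and
$\mu\in\sigma$. Since $\sigma$ has diameter at most $m$,
$$\xi_g/a_g(\mu)\le\mathrm e^{2\lambda m},\qquad
\xi_x/a_x(\mu)\ge\mathrm e^{\lambda(d(x,g)-2m)}.$$
Hence winners in $G$ exist, and they lie within distance $4m$ of $g$. The set of points of
$\sigma$ at which $x$ wins in $G$ is given by linear inequalities. These sets form a finite
closed convex cover of $\sigma$, so its nerve $N_\xi(\sigma)$ is a contractible subcomplex of
the full simplex on $G$. We have $N_\xi(\sigma')\subset N_\xi(\sigma)$ for
$\sigma'\subset\sigma$. If $\dim\sigma=m$, then $\dim N_\xi(\sigma)<m$, because no event of
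type 2) occurs.

Working with augmented complexes, let $\theta_\xi$ be the identity in degree $-1$, and define
$\theta_\xi(\sigma)$ inductively as the chain of least Euclidean norm in $N_\xi(\sigma)$ with
boundary $\theta_\xi(\partial\sigma)$. This is a chain map which is zero in degree $m$, and
$\theta_{g\xi}(g\sigma)=g\theta_\xi(\sigma)$. For fixed $\sigma$, the chain
$\theta_\xi(\sigma)$ is determined by the complexes $N_\xi(\sigma')$ with
$\sigma'\subset\sigma$. It is therefore a measurable function of $\xi$ with finitely many
values, and we can put $\theta=\int\theta_\xi\,d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
We may assume that $G\ne1$, and enlarge $S$ to a generating set as above. Extend the
differential and the augmentation $\epsilon$ of $P_*$ by zero to $F_*$. For $g\in G$ and a
basis element $u$ of $F_j$, define
$$\varphi(gu)=\epsilon(u)\,g\quad(j=0),\qquad
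\varphi(gu)=g\wedge\varphi(g\,\partial u)\quad(j>0).$$
This is an augmentation preserving $G$-chain map $F_*\to C_*$, because
$\partial(g\wedge c)=c-g\wedge\partial c$. By induction, $\varphi(gu)$ is a linear combination
of chains $g\wedge gs_1\wedge\dots\wedge gs_1\cdots s_j$ with $s_i\in S$. Each of these is zero
or a path. So $\varphi(F_j)\subset C_j(Y_m)$ for $j\le m$.

Take $\theta$ from Lemma \ref{squeeze}. Then $\theta\varphi$, extended by zero in degrees $>m$,
gives an augmentation preserving chain map $P_*\otimes\R\to C_*$. It is a homotopy equivalence
of projective resolutions, and it is zero in degree $m$. Therefore $H^m(G,M)=0$ for all
$\R G$-modules $M$. Every $\Q G$-module $M$ is a direct summand of $M\otimes_\Q\R$, so
$\cd_\Q G<m$.
\end{proof}

\begin{coro}\label{rational}
If $G$ is of type $FP_\infty$ and has periodic cohomology after some steps, then
$\cd_\Q G<\infty$.
\end{coro}

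\begin{proof}
We may assume $s,q\ge2$. Choose all $P_j$ finitely generated, and put
$K=K_s\oplus Q\cong K_{s+q}\oplus Q'$ as in Lemma \ref{basic}. There are exact sequences
\begin{gather*}
0\to K\to P_{s-1}\oplus Q\to P_{s-2}\to\dots\to P_0\to\Z\to0,\\
0\to K\to P_{s+q-1}\oplus Q'\to\dots\to P_s\oplus Q\to K\to0.
\end{gather*}
Splicing the first with infinitely many copies of the second gives a resolution by finitely
generated projectives in which only finitely many different maps occur. It has bounded support.
\end{proof}

\section{The Frobenius map}\label{frobenius}
From now on $k=\Z/p\Z$. In this section and the next, tensor products are over $k$. For a
group $W$, let $\Omega$ be the disjoint union of the sets $W/P$, where $P$ runs through the
finite $p$-subgroups of $W$, including the trivial one. Let $\beta=\beta_W\in H^1(W,I)$ be the
class of the augmentation sequence
\begin{equation}\label{aug}
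0\to I\to k\Omega\to k\to0.
\end{equation}
This sequence splits over the finite $p$-subgroups, hence by transfer over all finite
subgroups. If $\Omega'$ is a $W$-set in which every finite $p$-subgroup fixes a point, there
is a $W$-map $\Omega\to\Omega'$, so the corresponding class for $\Omega'$ is an image of
$\beta$. Similarly, for $W_0\le W$, the class $\beta_W^n\in H^n(W,I^{\otimes n})$ restricts to
zero on $W_0$ if and only if $\beta_{W_0}^n=0$.

We will need bounds which are uniform over a family of groups $(W_\alpha)$. For a family
$D=(D_\alpha)$ of bounded complexes of $kW_\alpha$-modules we therefore put
$$\HH^i(D)=\varinjlim_n\ \prod_\alpha H^{i+n}(W_\alpha,D_\alpha\otimes I_\alpha^{\otimes n}),$$
the maps being cup products with the classes $\beta_{W_\alpha}$. We write $V[t]$ for a module
$V$ placed in homological degree $t$, so that $\HH^i(V[t])=\HH^{i+t}(V)$. The functors $\HH^i$
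invert quasi-isomorphisms and have long exact sequences. If $\HH^0(k)=0$, there is an $n$ with
$\beta_{W_\alpha}^n=0$ for all $\alpha$.

The tensor product of \eqref{aug} with a sum of modules induced from finite subgroups splits.
Hence $\HH^*(D)=0$ if the $D_\alpha$ lie in a fixed finite range of degrees and consist of
projective modules or of permutation modules with finite stabilizers.

\begin{lemma}\label{negative}
For every family of groups, $\HH^{-q}(k)=0$ for all $q>0$.
\end{lemma}

\begin{proof}
The construction is the same for all $\alpha$, which we omit from the notation. For a pointed
simplicial set $X$, let $k[X]$ be the reduced free simplicial vector space and $C(X)$ its
normalized chain complex. Let $X_1$ be the simplicial $W$-set with two fixed vertices $*$ and
$o$, joined by one edge for each element of $\Omega$, and with base point $*$. Then $C(X_1)$
is the complex $k\Omega\to k$. For the smash power $X=X_1^{\wedge n}$ it follows that $C(X)$ is
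quasi-isomorphic to $I^{\otimes n}[n]$. Thus an element of $\HH^{-q}(k)$ is represented, for
some $n$, by a class $v\in H^{-q}(W,C(X))$, and we must show that $v$ maps to zero in
$\HH^{-q}(C(X))$.

Let $Z=X^{\wedge p}/\Sigma_p$ and let $\delta:X\to Z$ be the diagonal. Both $X$ and $Z$ have
dimension $\le np$. Both contain a fixed copy of $\{*,o\}$, preserved by $\delta$, and all
simplices outside it have finite stabilizers. So $\HH^*(k)\to\HH^*(C(X))$ and
$\HH^*(k)\to\HH^*(C(Z))$ are isomorphisms, and $\delta$ induces an isomorphism on $\HH^*$.
It suffices to prove that $\delta_*v=0$ in $H^{-q}(W,C(Z))$.

In each simplicial degree $k[Z]$ is the $p$-th symmetric power of $k[X]$, and
$$\delta_*\Big(\sum c_xx\Big)=\sum c_xx^p=\Big(\sum c_xx\Big)^p,\qquad c_x\in\Z/p\Z.$$
As a map of simplicial $W$-sets pointed at $0$, the map $\delta_*$ therefore factors as
$$k[X]\xrightarrow{\ \mathrm{diagonal}\ }k[X]\wedge k[X]
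\xrightarrow{\ (a,b)\mapsto ab^{p-1}\ }k[Z].$$
By the Dold--Kan correspondence, $H^{-q}(W,C(X))=\pi_q\operatorname{Map}_W(EW,k[X])$, and
likewise for $Z$. If $f:S^q\to\operatorname{Map}_W(EW,k[X])$ represents $v$, then $\delta_*f$
factors through the diagonal $S^q\to S^q\wedge S^q$. This map is null-homotopic, since $q>0$.
\end{proof}

\begin{lemma}\label{nilpotent}
\begin{itemize}
\item[i)] If $G$ has periodic cohomology over $k$ after some steps, then $\beta_G^n=0$ for
some $n$.
\item[ii)] Suppose that there are numbers $\ell,h$ and, for each $\alpha$, a complex $L_\alpha$
of projective $kW_\alpha$-modules in degrees $0,\dots,\ell$ with $0<\dim_kH_*(L_\alpha)\le h$.
Then there is an $n$ with $\beta_{W_\alpha}^n=0$ for all $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
For i) we take the family consisting of $G$ alone. Dimension shifting and Lemmas \ref{basic}
and \ref{negative} give
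$$\HH^0(k)\cong\HH^s(K_s)\cong\HH^s(K_{s+q})\cong\HH^{-q}(k)=0.$$

For ii), restriction to a subgroup of finite index prime to $p$ is injective in cohomology. So
we may assume that each $W_\alpha$ acts on $H_*(L_\alpha)$ through a finite $p$-group. After
splitting the family into finitely many parts, we may also assume that each
$\dim H_i(L_\alpha)$ is independent of $\alpha$. Each $V_i=(H_i(L_\alpha))$ then has a finite
filtration with quotients $k$, so that $\HH^j(V_i)=0$ for $j<0$.

Let $t$ be maximal with $V_t\ne0$, and let $L'$ be the cone of $V_t[t]\to L$. Its homology lies
in degrees $<t$, hence $\HH^{-t-1}(L')=0$. Thus $\HH^0(V_t)=\HH^{-t}(V_t[t])$ embeds in
$\HH^{-t}(L)=0$. Finally, $V_t$ contains a copy of $k$ with $\HH^{-1}(V_t/k)=0$. So $\HH^0(k)$
embeds in $\HH^0(V_t)=0$.
\end{proof}

\begin{coro}\label{weyl}
Suppose that $G$ has periodic cohomology over $k$ after some steps. Then $G$ has
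$\Z/p\Z$-periodic cohomology, and its finite $p$-subgroups are cyclic or generalized quaternion.
Moreover, there is an $n$ such that $\beta_{N/P}^n=0$ for every subgroup $N\le G$ and every
finite normal $p$-subgroup $P$ of $N$.
\end{coro}

\begin{proof}
By Lemma \ref{basic}\,i), each finite subgroup has bounded mod $p$ Betti numbers. This excludes
$\Z/p\Z\times\Z/p\Z$ and gives the assertion on $p$-subgroups.

Choose $r$ with $\beta_G^r=0$, and let $F$ be a projective $kG$-module. As $F$ is injective over
finite subgroups, $\Ext^i_{kG}(k\Omega\otimes M,F)=0$ for $i>0$ and all $M$. So the iterated
connecting map $\Ext^{j-r}_{kG}(I^{\otimes r},F)\to H^j(G,F)$ is surjective for $j\ge r$. It is
the Yoneda product with $\pm\beta_G^r$, hence $H^j(G,F)=0$. Lemma \ref{basic}\,iii) now provides
a periodicity class $e\in H^q(G,k)$.

Complete $e$ to a triangle $L\to k\to k[q]$ in the derived category of $kG$. Then
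$\Ext^j(L,-)=0$ for large $j$, so we may take for $L$ a complex of projectives in degrees
$0,\dots,\ell$. For $N$ and $P$ as above, $k\otimes_{kP}L$ is a complex of projective
$k[N/P]$-modules in the same degrees, with homology $H_*(P,L)$. This is non-zero in degree $0$.
It has dimension at most $4$ in each degree, because $\dim H_j(P,k)\le2$. We conclude by
applying Lemma \ref{nilpotent}\,ii) to the family of all the groups $N/P$.
\end{proof}

\section{Acyclic complexes}

\begin{theo}\label{acyclic}
Suppose that $G$ has periodic cohomology over $k$ after $s$ steps. Then there is a finite
dimensional $G$-$CW$-complex $X$ whose stabilizers are finite $p$-groups, such that $X^P$ is
$k$-acyclic for every finite $p$-subgroup $P$. If $p$ is odd, one can choose $\dim X\le s+3$.
\end{theo}

\begin{proof}
By a \emph{coefficient system} we mean a contravariant functor $M$ from the category of orbits
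$G/P$, with $P$ a finite $p$-subgroup, to $k$-vector spaces. We write $M(P)$ for $M(G/P)$, and
$\uk$ for the constant system. The free systems are the $k[\Theta^?]:P\mapsto k[\Theta^P]$,
where $\Theta$ is a $G$-set whose stabilizers are finite $p$-groups. We first show that $\uk$
has finite projective dimension.

\smallskip\noindent\emph{Step 1: a short resolution.}
Call a chain $\sigma=(P_0<\dots<P_j)$ of finite $p$-subgroups \emph{elementary} if $P_0$ contains
the Frattini subgroup $\Phi(P_j)$. Subchains of elementary chains are elementary. By Corollary
\ref{weyl} we have $j\le2$, and $j\le1$ if $p$ is odd. Let $R_j(P)$ be the vector space on the
elementary chains of length $j$ with $P\le P_0$. With the simplicial differential we obtain a
sequence of coefficient systems
\begin{equation}\label{short}
0\to R_2\to R_1\to R_0\to\uk\to0.
\end{equation}
We claim that it is exact. The complex of all chains with $P\le P_0$ is a cone with apex $P$.
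Filter its quotient by $R_*(P)$ according to the index $|P_j:P_0|$. The graded pieces are sums
of shifted reduced chain complexes of the posets $\{H:A<H<B\}$, for pairs $A<B$ with
$\Phi(B)\not\le A$. Such a poset is contracted by $H\le H\Phi(B)\ge A\Phi(B)$ (cf.~\cite{Q}).
This proves the claim.

Let $N_\sigma$ be the stabilizer of $\sigma$ and put $W=N_\sigma/P_0$. The functor
$V\mapsto k[(G/P_0)^?]\otimes_{kW}V$ is exact, because $W$ acts freely on $G/P_0$, and it is left
adjoint to the exact functor $M\mapsto M(P_0)$. It sends $k$ to the summand of $R_j$ given by the
orbit of $\sigma$. Hence
\begin{equation}\label{ext}
\Ext^i(R_j,M)=\prod_{(\sigma)}H^i(N_\sigma/P_0,M(P_0)),
\end{equation}
the product being over the conjugacy classes of elementary chains of length $j$.

\smallskip\noindent\emph{Step 2: finite projective dimension.}
Let $J$ be the kernel of $k[\Omega^?]\to\uk$. For coefficient systems $R'$ and $M$, let
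$$b:\Ext^i(R',M)\to\Ext^{i+1}(R',M\otimes J)$$
be the connecting map of $0\to M\otimes J\to M\otimes k[\Omega^?]\to M\to0$. On the factors in
\eqref{ext}, $b$ is cup product with the class of the augmentation sequence of $\Omega^{P_0}$.
Every finite $p$-subgroup of $N_\sigma/P_0$ fixes a point of $\Omega^{P_0}$, so this class is an
image of $\beta_{N_\sigma/P_0}$. By Corollary \ref{weyl}, $b^n=0$ on $\Ext^*(R_j,M)$ for all $j$
and $M$. As $b$ commutes up to sign with the long exact sequences in the first variable,
\eqref{short} implies that $b^{3n}=0$ on $\Ext^*(\uk,M)$.

Tensor products of free systems are free. For projective $M$ the sequence defining $b$ splits,
so $M\otimes J$ is projective too. Therefore the systems $k[\Omega^?]\otimes J^{\otimes i}$ form
a projective resolution of $\uk$ with syzygies $J^{\otimes i}$. Up to sign, the class
$b^{3n}(1)\in\Ext^{3n}(\uk,J^{\otimes3n})$ is represented by the identity of the $3n$-th syzygy.
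Since the class is zero, the inclusion of this syzygy splits, and $\uk$ has finite projective
dimension.

\smallskip\noindent\emph{Step 3: realization.}
Let $d\ge3$ be at least the projective dimension of $\uk$. Let $X'$ be the $(d-1)$-skeleton of a
classifying space for the family of finite $p$-subgroups. Its fixed sets $X'^P$ are
$(d-2)$-connected, and the system $P\mapsto H_{d-1}(X'^P,k)$ is projective. By the Eilenberg
swindle we can make it free, by attaching orbits of $(d-1)$-cells along constant maps. By the
Hurewicz Theorem, each basis element is represented by a map $S^{d-1}\to X'^P$. Attaching a cell
$G/P\times D^d$ along each of them gives the desired complex $X$, of dimension at most $d$.

\smallskip\noindent\emph{Step 4: the bound for odd $p$.}
Let $P$ be a finite normal $p$-subgroup of $N\le G$. We first note that
\begin{equation}\label{free}
H^j(N/P,F)=0\quad\text{for $j>s$ and all free $k[N/P]$-modules $F$.}
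\end{equation}
Indeed, $F\cong\tilde F^P$ for a free $kN$-module $\tilde F$, and $H^j(N/P,F)=H^j(N,\tilde F)$.
These groups vanish for $j>\dim X$, by the spectral sequence for the action of $N$ on $X$, and
they are periodic for $j>s$.

All finite $p$-subgroups are now cyclic, so $R_2=0$ and the elementary chains of length $1$ are
the pairs $C^p<C$ with $C\ne1$. Write $N(C)$ for the normalizer of $C$ in $G$. By \eqref{short}
and \eqref{ext}, $\Ext^*(\uk,M)$ lies in a long exact sequence with the maps
$$\rho-\iota:\ \prod_{(P)}H^j(N(P)/P,M(P))\longrightarrow
\prod_{(C),\,C\ne1}H^j(N(C)/C^p,M(C^p)).$$
Here $\rho$ is restriction from the factor $P=C^p$, and $\iota$ is inflation from the factor
$P=C$, followed by the coefficient map $M(C)\to M(C^p)$.

We claim that $\rho$ is bijective for $j\ge s+2$. The group $W=N(P)/P$ acts freely on $X^P$ outside
the disjoint union $Y$ of the $k$-acyclic complexes $X^C$ with $C\ne1$ and $C^p=P$. So the part of
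$\rho$ belonging to $P$ is the restriction $H^j_W(X^P,V)\to H^j_W(Y,V)$ in equivariant cohomology,
with $V=M(P)$. The functors $H^j_W(X^P,Y;-)$ vanish for $j>\dim X$. The highest non-zero one is
right exact, hence non-zero on a free module. By \eqref{free} its degree is at most $s+1$, which
proves the claim.

Next we claim that $\iota=0$ for $j\ge s+2$ if $M$ is free. In this case $V=M(C)$ is a sum of
modules $k[W/H]$, where $W=N(C)/C$ and the $H$ are finite cyclic $p$-groups. Inducing and adding
the periodicity sequences $0\to k\to kH\to kH\to k\to0$, we obtain an exact sequence
$$0\to V\to F\to F\to V\to0$$
with $F$ free. By \eqref{free}, multiplication with its class $\varepsilon\in\Ext^2_{kW}(V,V)$ maps
$H^{j-2}(W,V)$ onto $H^j(W,V)$ for $j\ge s+2$. The preimage $\tilde H$ of $H$ in $N(C)/C^p$ is
cyclic of order $p|H|$, so the inflation $H^2(H,k)\to H^2(\tilde H,k)$ is zero. Thus $\varepsilon$
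inflates to zero, and so does all of $H^j(W,V)$.

It follows that $\Ext^j(\uk,M)=0$ for $j\ge s+3$ and all free $M$. The projective dimension of
$\uk$, being finite, is therefore at most $s+2$. Now repeat Step 3 with $d=s+3$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{modp} and \ref{integral}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{modp}]
Clearly b) implies a), and a) implies c) by Corollary \ref{weyl} and Theorem \ref{acyclic}. The
remaining implication uses a standard argument (cf.~\cite[Ch.~X, \S6]{Br} and \cite{MT1}).

Let $X$ be as in c) and put $r=4(p-1)$. Automorphisms of $\Z/p\Z$ act trivially on
$H^r(\Z/p\Z,k)$, so a generator of this group determines a generator $c_C\in H^r(C,k)$ for every
group $C$ of order $p$. For a non-trivial cyclic or generalized quaternion $p$-group, restriction
to the subgroup of order $p$ is bijective on $H^r(-,k)$. By the stable element theorem, each finite
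$H\le G$ therefore has a unique class $c_H\in H^r(H,k)$ restricting to $c_C$ on all its subgroups
$C$ of order $p$. These classes are compatible. They define an element of $E_2^{0,r}$ in the
multiplicative spectral sequence
$$E_2^{i,j}=H^i(X/G,\{H^j(G_x,k)\})\Longrightarrow H^{i+j}(G,k).$$
As $X$ is finite dimensional, some $p^a$-th power of this element survives to a class
$e\in H^q(G,k)$. On each stabilizer $H$, cup product with $e$ is an isomorphism on $H^j(H,-)$ for
$j>0$. For the triangle $L\to k\to k[q]$ defined by $e$, we thus have $\Ext^j_{kH}(L,-)=0$ for
$j>q$. Hence $\Ext^j_{kG}(L,-)=0$ for $j>q+\dim X$, which gives b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
The rational chain complex of a complex as in i) is a projective resolution of $\Q$ of finite
length. Suppose conversely that $\cd_\Q G<\infty$. The group $G$ has periodic cohomology over every
$\Z/p\Z$, after the same number of steps. Theorem \ref{acyclic} provides $\Z/p\Z$-acyclic complexes
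$X_p$ whose dimensions are bounded independently of $p$. Choose $n\ge3$ larger than these dimensions
and than $\cd_\Q G$. Let $Y_p\subset X_p$ be the subcomplex of points with non-trivial stabilizer.
Attach free orbits of cells of dimension $\le n$ to $\coprod_pY_p$ so as to obtain an
$(n-1)$-connected complex $X$. Then $M=H_n(X,\Z)$ is $\Z$-free, and the augmented chain complex
$\tilde C(X)$ is quasi-isomorphic to $M[n]$.

Fix $p$. The subcomplex $\tilde C(Y_p,k)$ of $\tilde C(X,k)$ is quasi-isomorphic to
$C(X_p,Y_p;k)[-1]$, a complex of free modules in degrees $<n$. The quotient $C(X,Y_p;k)$ lies in
degrees $\le n$ and consists of projective $kG$-modules, because the cells outside $Y_p$ have
stabilizers of order prime to $p$. Hence $\Ext^j_{kG}(\tilde C(X,k),-)=0$ for $j>n$, that is, $M/pM$
is projective over $kG$. Likewise $M\otimes\Q$ is projective over $\Q G$, since $C(X,\Q)$ consists
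of projectives and $n>\cd_\Q G$.

So $M\otimes\Q$ and all the $M/pM$ have projective dimension $\le1$ over $\Z G$. The module
$M\otimes\Q/\Z$ has an ascending filtration with quotients of the form $M/pM$, so it has projective
dimension $\le1$ by Auslander's Lemma \cite{Au}. The sequence
$0\to M\to M\otimes\Q\to M\otimes\Q/\Z\to0$ shows the same for $M$. By the Eilenberg swindle, $M$ has
a free resolution of length $1$. Attaching the corresponding free cells of dimensions $n+1$ and
$n+2$ makes $X$ contractible, which proves i).

For ii), the action just constructed shows that $H^j(G,F)=0$ for $j>n+2$ and all projective
$\Z G$-modules $F$. Now apply Lemma \ref{basic}\,iii) and Theorem \ref{AS}.

For iii), let $e\in H^q(G,\Z)$ be as in Theorem \ref{AS}. Let $p^c$ bound the orders of the finite
$p$-subgroups, put $d=\dim X_p$ and choose $m$ with $qm>d$. The complex $X_p$ is $\Z/p^a\Z$-acyclic
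for all $a$. By the spectral sequence of the action, $p^{c(d+1)}$ annihilates
$H^{qm}(G,\Z/p^a\Z)$. For $z\in H_{qm}(G,\Z)$, the integer $p^{c(d+1)}\langle e^m,z\rangle$ is
therefore divisible by every power of $p$, and so it is zero. Thus $e^m$ vanishes in
$H^{qm}(G,\Q)$. Since cup product with $e^m$ is an isomorphism in high degrees,
$\cd_\Q G<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume a). Then $\cd_\Q G<\infty$ by Corollary \ref{rational}. As $G$ is countable, Theorems
\ref{integral}\,ii) and \ref{AS} give b). By Theorem \ref{integral}\,i), $G$ belongs to
$\mathbf H\mathfrak F$, and Kropholler and Mislin \cite{KM} proved that every group of type
$FP_\infty$ in $\mathbf H\mathfrak F$ admits a finite dimensional $\EG$. The finite abelian subgroups
are cyclic by Theorem \ref{modp}. So c) holds.

The other implications are known. Theorem \ref{AS} shows that b) implies a). If c) holds, the orders
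of the finite subgroups are bounded, as they are in every group of type $FP_\infty$ with
$\cd_\Q G<\infty$ \cite{K}. A group with such a bound and with a finite dimensional $\EG$ has periodic
cohomology after some steps if all its finite subgroups do \cite{MT1}. This gives a).
\end{proof}

\section{Some remarks and examples}\label{last}
In Theorem \ref{support} it is not enough to bound the ranks of the modules. Thompson's group $F$ has
a classifying space with two cells in each positive dimension \cite{BG}, and $\cd_\Q F=\infty$. Also,
$\Q$ cannot be replaced by $\Z$ in that theorem, as finite cyclic groups show.

For a group $G$ with periodic cohomology which is not of type $FP_\infty$, two questions remain. We do
not know whether $\cd_\Q G$ must be finite. By Theorem \ref{integral} a positive answer would prove (A),
and in particular (B) implies (A) for each group. To deduce (B), one would still have to pass from a
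proper action on a finite dimensional contractible complex to a finite dimensional $\EG$. This is a case
of the conjecture of Kropholler and Mislin, and it is known when the orders of the finite subgroups are
bounded \cite{KM}.

Finally we compare Theorem \ref{modp} with \emph{twisted $p$-periodic cohomology}. This notion of
\cite{MT2} asks for a character $\omega:G\to\hat\Z_p^\times$ and a class in $H^q(G,\hat\Z_p(\omega))$,
$q>0$, which induces isomorphisms in high degrees for all $p$-torsion modules of finite exponent. If
$\omega$ can be chosen trivial, $G$ has \emph{$p$-periodic cohomology}. Twisted $p$-periodicity implies
$\Z/p\Z$-periodicity \cite{MT2}, but it cannot be added to the list in Theorem \ref{modp}.

\begin{exam}
Let $p$ be odd and let $A=\Z_{p^\infty}\rtimes\langle t\rangle$, where $t$ has infinite order and acts by
multiplication with $1+p$. Let $G$ be the amalgam of $A$ and the free group on $a,b$ along $t=[a,b]$.
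Then $G$ has $\Z/p\Z$-periodic cohomology, but not twisted $p$-periodic cohomology.
\end{exam}

\begin{proof}
The vertex and edge groups have finite dimensional classifying spaces for proper actions, hence so does
$G$. Its finite subgroups are cyclic, so Theorem \ref{modp} gives the first assertion. Every character
$\omega:G\to\hat\Z_p^\times$ is trivial on the commutator $t$ and on the divisible group $\Z_{p^\infty}$,
hence on $A$. If $G$ had twisted $p$-periodic cohomology, then $A$ would have $p$-periodic cohomology by
Shapiro's Lemma. This contradicts \cite[Example 7.3]{MT2}.
\end{proof}

\end{document}
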